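# Centralizers and conjugacy of arbitrary mapping classes in the procongruence mapping class group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boggi determined the centralizer of a Dehn twist in the procongruence completion $\check\Gamma$ of a mapping class group $\Gamma$, and parametrized the closure of its conjugacy class. We extend both results to every mapping class, in every genus, and to a large class of finitely generated subgroups. It follows that mapping class groups, their congruence subgroups, and all finite-index subgroups of braid groups are conjugacy separable. The main new tool is a descent theorem: an isomorphism of profinite surface groups is a limit of homeomorphisms if its restriction to a regular $p$-cover is.

## 1. Introduction

A *surface* is connected, oriented, of finite type and of negative Euler characteristic. It has no boundary unless it is called compact. Homeomorphisms and embeddings preserve orientation.

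Let $\Gamma=\Gamma(S)$ be the mapping class group of $S$, with punctures allowed to be permuted, and let $P\Gamma(S)$ be the subgroup fixing each puncture. The group $\Gamma$ embeds in the profinite group $\operatorname{Out}(\hat\pi_1S)$ [Gr]. Its closure $\check\Gamma=\check\Gamma(S)$ is the *procongruence mapping class group*. A bar denotes closure. A *congruence subgroup* is the intersection of $\Gamma$ with an open subgroup of $\check\Gamma$.

### Previous results

* **Twists.** The main theorem of Boggi [B1, Theorem 5.1 and Corollary 6.1] parametrizes the powers of profinite Dehn twists by profinite curves. It shows that the centralizer in $\check\Gamma$ of a nontrivial power of a Dehn twist is the closure of the stabilizer of its curve. Hoshi and Mochizuki [HM] obtained related results. Boggi and Zalesskii [BZ1] extended the theorem to multitwists, and Boggi [B2] to pro-$\mathcal C$ completions.
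* **Torsion.** Finite $p$-subgroups [BZ2] and finite solvable subgroups [B3] have been treated in genus at most $2$. These arguments use cohomological goodness of $\Gamma$ and the congruence subgroup property. Neither is known in higher genus.
* **Pseudo-Anosov classes.** Liu [Li] proved that the conjugacy class of a mapping class in $\operatorname{Out}(\hat\pi_1S)$ determines its topological conjugacy class up to finite ambiguity. Xu [Xu] recently proved profinite rigidity among lattices of $\mathrm{PSL}_2(\mathbb C)$. His theorem directly gives the case of a single pseudo-Anosov class below, and I claim no novelty for that case.

### New results

Call a subgroup $H\le\Gamma$ **rigid** if
$$\{x\in\check\Gamma:\ xHx^{-1}\subset\Gamma\}=\Gamma\cdot\overline{C_\Gamma(H)}.$$
Equivalently, every such $x$ is a limit of elements $g_n\in\Gamma$ with $g_nhg_n^{-1}=xhx^{-1}$ for all $h\in H$.

**Theorem A.** *Let $S$ be any surface. Let $H\le\Gamma(S)$ be a finitely generated subgroup whose image in $\operatorname{Aut}H_1(S;\mathbb Z/m)$ is solvable for some $m\ge3$. Then $H$ is rigid. In particular $C_{\check\Gamma}(H)=\overline{C_\Gamma(H)}$.*

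The hypothesis holds for every cyclic subgroup and every finite solvable subgroup. It also holds for every finitely generated subgroup of $\Gamma[m]$, the kernel of the action on $H_1(S;\mathbb Z/m)$.

**Corollary B.** *For every $f\in\Gamma$ we have $C_{\check\Gamma}(f)=\overline{C_\Gamma(f)}$. The map $x\mapsto xfx^{-1}$ is a homeomorphism from $\check\Gamma/\overline{C_\Gamma(f)}$ onto the closure of the conjugacy class of $f$. This closure meets $\Gamma$ exactly in the conjugacy class of $f$.*

When $f$ is an integral power of a Dehn twist, this is Boggi's parametrization and centralizer theorem.

**Corollary C.**

1. *Every congruence subgroup of $\Gamma(S)$, including $\Gamma(S)$ itself, is conjugacy separable. Congruence quotients suffice to separate conjugacy classes.*
2. *If $S$ has genus at most $2$, every finite-index subgroup of $\Gamma(S)$ is conjugacy separable.*
3. *Every finite-index subgroup of an Artin braid group $B_n$ is conjugacy separable.*

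To my knowledge, Theorem A is new for periodic classes in arbitrary genus, for general reducible classes, and for general subgroups of $\Gamma[m]$. Corollary C is also new in this generality. The periodic case rests on the descent theorem of Section 3, which needs goodness only for surface braid groups.

The proof uses Boggi's description of multicurve stabilizers as an input and does not reprove it. Xu's preprint is used only in Lemma 5.2, so the results for subgroups without pseudo-Anosov pieces do not depend on it. I do not treat non-solvable finite subgroups, or the centralizers of general profinite powers $f^k$ with $k\in\hat{\mathbb Z}$.

## 2. Quoted results

**(F1) Surface groups.** The group $\pi_1S$ is conjugacy separable [St]. The group $\hat\pi_1S$ is torsion-free and has trivial centre. If $u\ne1$ is represented by a simple closed curve, then $\overline{\langle u\rangle}\cong\hat{\mathbb Z}$ is the centralizer of $u^k$ for each integer $k\neq0$ [B1, Lemma 4.3]. If $W\subset S$ is a compact $\pi_1$-injective subsurface, then $\hat\pi_1W$ embeds in $\hat\pi_1S$ as a self-normalizing subgroup [B2, Lemma 3.2].

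Conjugacy separability has a consequence that we use often. Suppose $g_n\to x$ in $\check\Gamma$ and each $g_n$ permutes a fixed finite set of oriented free homotopy classes. Then for large $n$, $g_n$ induces the same permutation as $x$. In particular $P\Gamma(S)$ is a congruence subgroup.

**(F2) Multicurves** [B1, Proposition 3.4, Theorems 4.2 and 4.5]. For a nonperipheral essential simple closed curve $\gamma$, let $[\gamma]$ be the conjugacy class of the subgroup $\overline{\langle\gamma\rangle}\le\hat\pi_1S$. For a multicurve $\sigma$, put $[\sigma]=\{[\gamma]:\gamma\in\sigma\}$. Let $\Gamma_\sigma$ be the stabilizer of $\sigma$. Let $\Gamma^0_\sigma$ be the subgroup fixing each puncture and each oriented curve of $\sigma$.

* (a) If $\sigma,\sigma'$ are multicurves and $x\in\check\Gamma$ satisfies $x[\sigma]=[\sigma']$, then $x$ is a limit of mapping classes taking $\sigma$ to $\sigma'$.
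* (b) Let $S_i$ be the components of $S\setminus\sigma$, and let $T\cong\mathbb Z^\sigma$ be generated by the twists about $\sigma$. Then $\overline T=T\otimes\hat{\mathbb Z}$, and cutting induces an exact sequence
$$1\to\overline T\to\overline{\Gamma^0_\sigma}\to\prod_i\overline{P\Gamma(S_i)}\to1 .$$

Boggi works in $P\Gamma$. Statement (a) passes to $\Gamma$ because $\check\Gamma=\Gamma\cdot\overline{P\Gamma}$. By (F1), $\Gamma\cap\overline{\Gamma_\sigma}=\Gamma_\sigma$, and $\Gamma_\sigma^0$ is open in $\Gamma_\sigma$.

**(F3) The Birman sequence.** For a finite set $\Sigma\subset S$, let $\Gamma(S,\Sigma)\le\Gamma(S\setminus\Sigma)$ be the subgroup preserving $\Sigma$. Let $B$ be the surface braid group $\ker(\Gamma(S,\Sigma)\to\Gamma(S))$. Taking closures in $\check\Gamma(S\setminus\Sigma)$ gives an exact sequence
$$1\to\hat B\to\overline{\Gamma(S,\Sigma)}\to\check\Gamma(S)\to1,$$
where $\hat B$ is the full profinite completion. This follows by iterating the one-point sequence of [B1, §3] and then allowing permutations of the punctures.

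**(F4) Finite $p$-subgroups of good groups** [BZ2, Theorem A]. Let $E$ be a residually finite, cohomologically good group which virtually has a finite classifying space. Every finite $p$-subgroup of $\hat E$ is conjugate into $E$. For every finite $p$-subgroup $K\le E$ we have $C_{\hat E}(K)=\overline{C_E(K)}$.

We apply this only when $E\le\Gamma(S,\Sigma)$ is the preimage of a finite subgroup of $\Gamma(S)$. Such a group is virtually an iterated extension of $\pi_1S$ by finitely generated free groups, so it satisfies the hypotheses. By (F3), its closure is $\hat E=E\hat B$.

**(F5) JSJ decompositions** ([WZ] in the closed case, [Wi] with boundary). Let $M,M'$ be mapping tori of compact surfaces. Let $\Phi:\hat\pi_1M\to\hat\pi_1M'$ be an isomorphism matching the conjugacy classes of the closures of the boundary subgroups. Then $\Phi$ matches the conjugacy classes of the closures of the JSJ torus subgroups.

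**(F6) Hyperbolic 3-manifolds** [Xu]. Lattices in $\mathrm{PSL}_2(\mathbb C)$ with isomorphic profinite completions are isomorphic, and $\operatorname{Out}(\Lambda)\to\operatorname{Out}(\hat\Lambda)$ is an isomorphism for every such lattice $\Lambda$. Thus every isomorphism $\hat\Lambda\to\hat\Lambda'$ is, up to an inner automorphism, the completion of an isomorphism $\Lambda\to\Lambda'$.

**(F7) Finite group actions.** Every finite subgroup $K\le\Gamma(S)$ is realized by a group of conformal automorphisms [Ke]. For such a realization, $N_\Gamma(K)$ is the group of homeomorphisms normalizing $K$, modulo isotopy through such homeomorphisms [BH, MH].

**(F8) Reduction theory** [Iv, Chapters 1 and 7]. Write $\sigma(f)$ for the canonical reduction system of $f$. It is unchanged on passing to a nonzero power. A class is pseudo-Anosov exactly when it has infinite order and $\sigma(f)=\emptyset$.

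For $m\ge3$, the group $\Gamma[m]$ is torsion-free. An element of $\Gamma[m]$ that preserves a multicurve preserves each of its curves and each complementary component. For every $H\le\Gamma$ there is an $H$-invariant multicurve, possibly empty, with the following property: on each complementary component, $H\cap\Gamma[m]$ induces either the trivial group or a group containing a pseudo-Anosov class.

## 3. Descent along $p$-covers

Call an isomorphism $a:\hat\pi_1X\to\hat\pi_1X'$ **geometric** if it is a limit of isomorphisms induced by base-point-preserving homeomorphisms $X\to X'$. This depends only on the outer class of $a$. The geometric automorphisms of $\hat\pi_1X$ are the representatives of elements of $\check\Gamma(X)$.

For an open subgroup $U$, say that $a$ is **geometric on $U$** if $U\to a(U)$ is geometric as an isomorphism between the groups of the two corresponding covers. Geometric isomorphisms are closed under composition and inversion. They are geometric on every open subgroup, because the approximating homeomorphisms eventually lift to the given pair of covers.

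**Theorem 3.1 (Descent).** *Let $X,X'$ be surfaces with at least one puncture, and let $a:\hat\pi_1X\to\hat\pi_1X'$ be an isomorphism. If $a$ is geometric on an open normal subgroup $U$ of prime-power index, then $a$ is geometric.*

The idea is to puncture $X$ further, so that it contains two differently embedded copies of its compact core. We extend $a$ by the identity from each copy, and use (F4) to show that the two extensions differ by a geometric automorphism. We then compare them on a cover that is the given cover over one copy and is trivial over the other.

### 3.1 Preliminaries

Suppose a finite group $K$ acts freely on $Y$. Since $\hat\pi_1Y$ has trivial centre, conjugation identifies $\hat\pi_1(Y/K)$ with the preimage of $K$ in $\operatorname{Aut}(\hat\pi_1Y)$. Hence an isomorphism whose outer class conjugates one such deck group to another extends uniquely to the groups of the quotient surfaces. In particular there is a continuous homomorphism
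$$q:N_{\operatorname{Out}(\hat\pi_1Y)}(K)\longrightarrow\operatorname{Out}(\hat\pi_1(Y/K)),\qquad\ker q=K.\tag{3.1}$$
By (F7), $q$ maps $N_{\Gamma(Y)}(K)$ onto the congruence subgroup of $\Gamma(Y/K)$ preserving $\pi_1Y$.

**Lemma 3.2.** *Let $W\subset S$ be a compact $\pi_1$-injective subsurface. Let $\varphi$ be a geometric automorphism of $\hat\pi_1S$ which preserves $\hat\pi_1W$ and fixes the conjugacy class of each oriented component of $\partial W$. Then $\varphi|_{\hat\pi_1W}$ is geometric.*

*Proof.* Let $\sigma$ be the multicurve formed by the nonperipheral isotopy classes in $\partial W$. By (F2a), the outer class of $\varphi$ is a limit of elements $g_n\in\Gamma_\sigma$. For large $n$, $g_n$ fixes every oriented component of $\partial W$ up to isotopy. It therefore has a representative preserving $W$ and a base point in $W$.

A subsequence of the induced automorphisms converges to some $\varphi'$, which preserves $\hat\pi_1W$ and is geometric there. Write $\varphi=\operatorname{inn}(y)\varphi'$. Then $y$ normalizes $\hat\pi_1W$, so $y\in\hat\pi_1W$ by (F1). ∎

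Let $R$ be a compact surface with nonempty boundary. Choose a finite set $O\subset\partial R$ meeting every boundary component. Write $\hat\pi(R)$ for the profinite completion of the fundamental groupoid of $R$ on $O$.

Suppose the oriented boundaries of $R$ and $R'$ have been identified. A **$\partial$-isomorphism** $\hat\pi(R)\to\hat\pi(R')$ is a continuous isomorphism which is the identity on $O$ and on all paths in the boundary.

**Lemma 3.3.** *A $\partial$-isomorphism $b$ which is geometric on a vertex group is a limit of $\partial$-isomorphisms induced by homeomorphisms equal to the identity on the boundary.*

*Proof.* Choose homeomorphisms $h_n:R\to R'$ whose outer classes converge to that of $b$. For large $n$ they match the boundary components as $b$ does, so we may isotope them to be the identity on the boundary. A subsequence then converges to a $\partial$-isomorphism $b'$.

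The automorphism $b'^{-1}b$ is inner on a vertex group. So there are elements $w_o\in\hat\pi_1(R,o)$ such that it sends each path $e$ from $o$ to $o'$ to $w_o\,e\,w_{o'}^{-1}$.

It fixes the boundary loop $u_o$ at $o$, so $w_o=u_o^{k(o)}$ with $k(o)\in\hat{\mathbb Z}$, by (F1). It also fixes boundary arcs, so $k(o)$ depends only on the boundary component containing $o$. Thus $b'^{-1}b$ is a product of $\hat{\mathbb Z}$-powers of boundary twists. It is therefore a limit of products of their integral powers. ∎

Let $a$ be a $\partial$-automorphism of $\hat\pi(R)$, and let $j:R\to Z$ be an embedding in a surface. By van Kampen's theorem for groupoids, there is a unique automorphism $a_j$ of the completed fundamental groupoid of $Z$ on $j(O)$ which is $a$ on $j(R)$ and the identity on $Z\setminus\operatorname{int}j(R)$.

**Lemma 3.4.** *Let $j$ be $\pi_1$-injective. Let $\tilde Z\to Z$ be a connected finite cover, and let $\tilde R\to R$ be its pull-back by $j$.*

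1. *If $\tilde R$ is connected and $a$ is geometric on $\hat\pi_1\tilde R$, then $a_j$ is geometric on $\hat\pi_1\tilde Z$.*
2. *If $\tilde R\to R$ is a trivial cover and $a_j$ is geometric on $\hat\pi_1\tilde Z$, then $a$ is geometric.*

*Proof.* The cover $\tilde Z$ is given by an action of the groupoid of $Z$ on the fibres over $j(O)$. Precomposing this action with $a_j^{-1}$ defines a cover $\tilde Z'$ with the same fibres. The two covers are identified over $Z\setminus\operatorname{int}j(R)$. Let $\tilde R'$ be the pull-back of $\tilde Z'$ by $j$.

The automorphism $a_j$ lifts to an isomorphism between the completed groupoids of $\tilde Z$ and $\tilde Z'$. It sends the lift of a path $e$ starting at a point $s$ to the lift of $a_j(e)$ starting at $s$. On vertex groups this is the restriction of $a_j$. Over $Z\setminus\operatorname{int}j(R)$ it is the identity, and over $j(R)$ it is the lift $\tilde a:\hat\pi(\tilde R)\to\hat\pi(\tilde R')$ of $a$.

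In case 1, $\tilde a$ is a $\partial$-isomorphism to which Lemma 3.3 applies. Extend the approximating homeomorphisms $\tilde R\to\tilde R'$ by the identity. The resulting homeomorphisms $\tilde Z\to\tilde Z'$ converge to the lift of $a_j$.

In case 2, the action of a path in $R$ on the fibres depends only on its endpoints. Hence $\tilde Z'=\tilde Z$, and the lift of $a_j$ acts as $a$ on each copy of $R$. Apply Lemma 3.2 to one of these copies. ∎

### 3.2 Proof of Theorem 3.1

**Step 1: we may assume that $a$ is a $\partial$-automorphism.**

Let $u$ be a positively oriented loop around a puncture of $X$, and let $k$ be its order modulo $U$. Since $a$ is geometric on $U$, the element $a(u^k)$ is conjugate to $u'^{k'}$, where $u'$ is a positively oriented puncture loop of $X'$ and $k'$ is a positive integer. By (F1), $a(u)$ is conjugate to $u'^\lambda$ with $\lambda\in\hat{\mathbb Z}$ and $\lambda k=k'$. Thus $\lambda$ is a positive integer. It is also a unit of $\hat{\mathbb Z}$, because $u$, and hence $a(u)$, topologically generates its own centralizer. So $\lambda=1$.

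The same argument applies to $a^{-1}$. Therefore $a$ induces a bijection between the oriented puncture classes. The two free groups have equal rank, so $X$ and $X'$ are homeomorphic. After composing with a homeomorphism, we may assume that $X'=X$ and that $a$ fixes each puncture class.

Let $R\subset X$ be a compact core, and let $O$ contain one point of each boundary component. Take $o_0\in O$ as base point. After an inner modification, $a(u_{o_0})=u_{o_0}$. For each other $o\in O$ choose a path $e_o$ from $o_0$ to $o$, and write
$$a(e_ou_oe_o^{-1})=w_o\,e_ou_oe_o^{-1}\,w_o^{-1}.$$
Setting $a(e_o)=w_oe_o$ extends $a$ to a $\partial$-automorphism of $\hat\pi(R)$.

**Step 2: two copies of the core.**

Let $\Theta\subset X$ be a finite graph onto which $X$ deformation retracts. Let $\Theta'$ be an isotopic copy meeting $\Theta$ transversally, away from the vertices, in a nonempty finite set. Each complementary region of the connected graph $\Theta\cup\Theta'$ is a disc or a once-punctured disc.

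Remove one point from each unpunctured region. Call the set of removed points $P$, and put $Z=X\setminus P$. Then $Z$ deformation retracts onto $\Theta\cup\Theta'$.

Let $j,j':R\to Z$ parametrize thin regular neighbourhoods of $\Theta$ and $\Theta'$. Choose them so that, as maps into $X$, both are isotopic to the inclusion of $R$.

Let $i:\hat\pi_1Z\to\hat\pi_1X$ be the natural surjection. Both $a_j$ and $a_{j'}$ induce the outer class of $a$ on $\hat\pi_1X$. So their outer classes have representatives $\alpha,\alpha'\in\operatorname{Aut}(\hat\pi_1Z)$ with
$$i\alpha=i\alpha'=ai .$$

**Step 3: the automorphism $c=\alpha'\alpha^{-1}$ is geometric.**

Put $V=i^{-1}(U)$ and $V'=i^{-1}(aU)$, so that $\alpha V=\alpha'V=V'$. The cover of $Z$ belonging to $V$ pulls back, under both $j$ and $j'$, to the cover of $R$ belonging to $U$. By Lemma 3.4(1), $\alpha$ and $\alpha'$ are geometric on $V$. Hence $c$ restricts to a geometric automorphism of $V'$.

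Let $Y\to X$ be the cover belonging to $aU$. Its deck group $K$ is a $p$-group for some prime $p$. Let $\Sigma\subset Y$ be the preimage of $P$. Then $V'=\hat\pi_1(Y\setminus\Sigma)$, and $c|_{V'}$ defines a class $\tilde c\in\check\Gamma(Y\setminus\Sigma)$.

The identity $ic=i$ has two consequences.

* The automorphism $c|_{V'}$ induces the identity on $\hat\pi_1Y$. In particular it preserves $\Sigma$, the set of punctures whose loops die in $Y$. By (F3), $\tilde c$ lies in the profinite braid group $\hat B$ of $(Y,\Sigma)$.
* The automorphism $c$ induces the identity on $\hat\pi_1Z/V'=K$. So $\tilde c$ commutes with $K\le\Gamma(Y,\Sigma)$.

Apply (F4) to $E=B\rtimes K$. It shows that $\tilde c$ is a limit of mapping classes of $Y\setminus\Sigma$ commuting with $K$. Now apply the homomorphism (3.1) for the cover $Y\setminus\Sigma\to Z$. The outer class of $c$ is $q(\tilde c)$, so it is a limit of mapping classes of $Z$.

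**Step 4: a mixed cover.**

Let $d$ be the index of $U$. Over $\Theta$, take the restriction of the cover of $X$ belonging to $U$. Over $\Theta'$, take the trivial cover of degree $d$. Identify their fibres over each point of $\Theta\cap\Theta'$ by any bijection. This gives a connected cover of $\Theta\cup\Theta'$, and hence a connected cover $\tilde Z\to Z$.

The pull-back of $\tilde Z$ by $j$ is the cover belonging to $U$. By Lemma 3.4(1), $\alpha$ is geometric on $\hat\pi_1\tilde Z$. By Step 3, so is $\alpha'=c\alpha$. The pull-back of $\tilde Z$ by $j'$ is trivial, so Lemma 3.4(2) shows that $a$ is geometric. ∎

## 4. Finite solvable subgroups

**Proposition 4.1.** *Every finite $p$-subgroup $K\le\Gamma(S)$ is rigid.*

*Proof.* Suppose $K'=xKx^{-1}\subset\Gamma(S)$. Realize $K$ by homeomorphisms. Choose a nonempty finite $K$-invariant set $\Sigma$ containing all points with nontrivial stabilizer. Then $K$ acts freely on $S^\circ=S\setminus\Sigma$, and this action defines a subgroup $K^\circ\le\Gamma(S,\Sigma)$.

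Let $E'\le\Gamma(S,\Sigma)$ be the preimage of $K'$. Lift $x$ to $y\in\overline{\Gamma(S,\Sigma)}$. The group $yK^\circ y^{-1}$ is a finite $p$-subgroup of $\hat E'=E'\hat B$. By (F4), some element of $\hat B$ conjugates it into $E'$. After changing the lift $y$, we may therefore assume that
$$K'^\circ:=yK^\circ y^{-1}\subset\Gamma(S,\Sigma).$$

Realize $K'^\circ$ by homeomorphisms of $S^\circ$. This action is free. Indeed, a nontrivial element with a fixed point would give torsion in the preimage of $K'^\circ$ in $\operatorname{Aut}(\hat\pi_1S^\circ)$, and that preimage is conjugate to the torsion-free group $\hat\pi_1(S^\circ/K^\circ)$.

As explained before (3.1), a representative of $y$ now extends to an isomorphism
$$a:\hat\pi_1(S^\circ/K^\circ)\to\hat\pi_1(S^\circ/K'^\circ).$$
It is geometric on $\hat\pi_1S^\circ$. By Theorem 3.1, it is a limit of isomorphisms induced by homeomorphisms $h_n$.

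For large $n$, $h_n$ matches the two covering subgroups and induces the same isomorphism $K^\circ\to K'^\circ$ as $a$. The based lifts of the $h_n$ to $S^\circ$ then converge to $y$ and conjugate $K^\circ$ exactly as $y$ does. They eventually preserve $\Sigma$. Forgetting $\Sigma$ gives the required approximation of $x$. ∎

**Proposition 4.2.** *Every finite solvable subgroup $G\le\Gamma(S)$ is rigid.*

*Proof.* We use induction on $|G|$, for all surfaces at once. Assume $G\neq1$, and choose a nontrivial normal $p$-subgroup $K$ of $G$. Realize $K$ by homeomorphisms. This time let $\Sigma$ be exactly the set of points with nontrivial $K$-stabilizer; it may be empty. Define $K^\circ$ as before, and put
$$Y=(S\setminus\Sigma)/K,\qquad N=N_{\Gamma(S)}(K),\qquad N^\circ=N_{\Gamma(S,\Sigma)}(K^\circ).$$
By (F7), forgetting $\Sigma$ gives an isomorphism $N^\circ\to N$. In particular $C_B(K^\circ)=1$.

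We claim that the continuous surjection $\overline{N^\circ}\to\overline N$ is also an isomorphism. An element of its kernel lies in $\hat B$ and normalizes $K^\circ$. It therefore centralizes $K^\circ$, because $\hat B$ is normal and meets $K^\circ$ trivially. Put $E=B\rtimes K^\circ$. The group $C_E(K^\circ)$ is finite, so (F4) gives $C_{\hat E}(K^\circ)=C_E(K^\circ)$. Hence the kernel lies in $C_B(K^\circ)=1$.

Combining this isomorphism with (3.1), we obtain a continuous homomorphism
$$q:\overline N\to\check\Gamma(Y)$$
with kernel $K$, such that $q(N)$ is a congruence subgroup of $\Gamma(Y)$.

Now suppose $xGx^{-1}\subset\Gamma(S)$. By Proposition 4.1, after multiplying $x$ on the left by a mapping class, we may assume that $x\in\overline{C_\Gamma(K)}\subset\overline N$. Then both $G$ and $xGx^{-1}$ lie in $N$.

By induction, $q(G)\cong G/K$ is rigid in $\Gamma(Y)$. So $q(x)$ is a limit of mapping classes of $Y$ which conjugate $q(G)$ as $q(x)$ does. Since $q(N)$ is a congruence subgroup, these classes are eventually of the form $q(g_n)$ with $g_n\in N$. After passing to a subsequence and multiplying by a fixed element of $K$, we may assume that $g_n\to x$.

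For $h\in G$, the elements $(g_nhg_n^{-1})(xhx^{-1})^{-1}$ lie in the finite group $K$ and tend to $1$. They are therefore eventually equal to $1$. ∎

## 5. Reduction curves and pseudo-Anosov classes

Write $\Pi=\pi_1S$. Suppose that $f,f'\in\Gamma$ and $xfx^{-1}=f'$ with $x\in\check\Gamma$. As in [Li], we pass to the mapping tori $M_f$ and $M_{f'}$ of a compact core of $S$.

Their completed fundamental groups have the form $\hat\Pi\rtimes\hat{\mathbb Z}$, with stable letters $t,t'$ acting by representatives $\varphi,\varphi'$ of $f,f'$. If $\xi$ represents $x$, then $\xi\varphi\xi^{-1}=\operatorname{inn}(w)\varphi'$ for some $w\in\hat\Pi$. Hence there is an isomorphism
$$\Phi:\hat\pi_1M_f\to\hat\pi_1M_{f'},\qquad\Phi|_{\hat\Pi}=\xi,\qquad\Phi(t)=wt'.\tag{5.1}$$
It commutes with the projections to $\hat{\mathbb Z}$.

**Lemma 5.1.** *We have $x[\sigma(f)]=[\sigma(f')]$. In particular, if $f$ is pseudo-Anosov then so is $f'$.*

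*Proof.* After passing to a common power, we may assume that $f,f'\in\Gamma[3]$. By (F1), the closure of a boundary torus group is then the centralizer of a puncture loop. So $\Phi$ matches the boundary subgroups, and (F5) applies.

The JSJ tori of $M_f$ are the suspensions of the curves $\gamma\in\sigma(f)$. The closure of the group of such a torus meets $\hat\Pi$ in $\overline{\langle\gamma\rangle}$. It also surjects onto $\hat{\mathbb Z}$, so all its conjugates are conjugates by elements of $\hat\Pi$. Intersecting the matched torus groups with $\hat\Pi$ proves the first claim. The second follows from (F8). ∎

**Lemma 5.2.** *If $f$ is pseudo-Anosov and $xfx^{-1}\in\Gamma$, then $x=gf^k$ with $g\in\Gamma$ and $k\in\hat{\mathbb Z}$.*

*Proof.* By Lemma 5.1 and Thurston's hyperbolization theorem, both mapping torus groups are lattices in $\mathrm{PSL}_2(\mathbb C)$. By (F6), the isomorphism (5.1) has the form $\hat\psi\circ\operatorname{inn}(z)$, where $\psi$ is an isomorphism of the discrete groups.

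The map $\psi$ commutes with the projections to $\mathbb Z$, so it preserves $\Pi$. Let $g\in\operatorname{Out}(\Pi)$ be the class of $\psi|_\Pi$, and let $k$ be the image of $z$ in $\hat{\mathbb Z}$. Then $x=gf^k$, and so $g\in\check\Gamma$.

If $S$ has punctures, it follows from (F1) that $g$ permutes the oriented puncture classes of $\Pi$. If $S$ is closed, $g$ preserves the intersection form. In both cases $g\in\Gamma$, by the Dehn–Nielsen–Baer theorem. ∎

The next lemma allows us to pass from elements to subgroups. The idea of filtering trace functions at the trivial representation comes from Bass and Lubotzky [BL].

**Lemma 5.3.** *Let $f,h\in\Gamma$, and suppose that $h$ does not commute with $f^n$ for any integer $n\neq0$. If $k\in\hat{\mathbb Z}$ and $f^khf^{-k}\in\Gamma$, then $k\in\mathbb Z$.*

*Proof.* Choose $e\geq1$ with $f^e\in\Gamma[3]$. The commutator $u=[f^e,h]$ is a nontrivial element of $\Gamma[3]$, so it has infinite order. It therefore moves some simple closed curve $\gamma$ to a different curve $\delta$.

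*A linear representation detecting $u$.* The affine variety $\operatorname{Hom}(\Pi,\mathrm{GL}_2\mathbb C)$ is irreducible. This is clear when $\Pi$ is free, and is proved in [RBC] for closed surfaces. Let $\mathcal O$ be its coordinate ring, and let $\mathfrak m$ be the ideal of the trivial representation.

The trace functions of $\gamma$ and $\delta$ differ, since these curves have different lengths in some hyperbolic structure. By Krull's intersection theorem, they differ modulo $\mathfrak m^c$ for some $c$.

Let $I\subset\mathbb Z\Pi$ be the augmentation ideal, and let $J$ be the additive span of the elements $ab-ba$. Put
$$L=\bigl(\mathbb Z\Pi/(I^c+J)\bigr)/\text{torsion}.$$
This is a free abelian group of finite rank on which $\Gamma$ acts. The trace map $\mathbb Z\Pi\to\mathcal O/\mathfrak m^c$ factors through $L$. Hence $u$ acts nontrivially on $L$.

Each ring $(\mathbb Z/n)\Pi/I^c$ is finite, and the image of $\Pi$ in its unit group is a finite characteristic quotient. So the action extends continuously to $\check\Gamma\to\mathrm{GL}(L\otimes\hat{\mathbb Z})$.

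*An infinite orbit.* Let $\theta$ be conjugation by $f$ on $A=\operatorname{End}(L)$, and let $v\in A$ be the image of $h$. Then $\theta^ev\neq v$.

Filtering by powers of $I$ shows that the eigenvalues of $f^e$ on $L$ are products of its eigenvalues on $H_1(S;\mathbb Z)$. These are algebraic units congruent to $1$ modulo $3$. The same is therefore true of the eigenvalues of $\theta^e$. The only root of unity congruent to $1$ modulo $3$ is $1$.

If the $\theta$-orbit of $v$ were finite, then $\theta^e$ would have finite order on its span, and so would be trivial there. This is impossible, so the orbit is infinite.

*Conclusion.* By hypothesis $\theta^kv\in A$. The elements $v$ and $\theta^kv$ of the polycyclic group $A\rtimes_\theta\mathbb Z$ are conjugate in its profinite completion. Polycyclic groups are conjugacy separable, by a theorem of Remeslennikov and Formanek [Fo]. Hence $\theta^kv=\theta^nv$ for some $n\in\mathbb Z$.

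Let $A_0\le A$ be the span of the orbit of $v$. Then $\theta^{k-n}$ is trivial on $A_0\otimes\hat{\mathbb Z}$. For each prime $\ell$, the element $\theta$ has infinite order in the virtually pro-$\ell$ group $\mathrm{GL}(A_0\otimes\mathbb Z_\ell)$. So $\hat{\mathbb Z}$ acts faithfully on $A_0\otimes\hat{\mathbb Z}$ through $\theta$, and $k=n$. ∎

**Proposition 5.4.** *Every finitely generated subgroup $H\le\Gamma$ containing a pseudo-Anosov class $f$ is rigid.*

*Proof.* Suppose $xHx^{-1}\subset\Gamma$. By Lemma 5.2, we may assume that $x=f^k$ with $k\in\hat{\mathbb Z}$.

If some $h\in H$ commutes with no nonzero power of $f$, then $k\in\mathbb Z$ by Lemma 5.3, and $x\in\Gamma$.

Otherwise, finite generation gives $e\geq1$ with $f^e\in C_\Gamma(H)$. Write $k=n+ek'$ with $n\in\mathbb Z$ and $k'\in\hat{\mathbb Z}$. Then $x=f^n(f^e)^{k'}\in\Gamma\cdot\overline{C_\Gamma(H)}$. ∎

## 6. Proof of Theorem A

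Put $H_0=H\cap\Gamma[m]$, so that $H/H_0$ is finite and solvable. Suppose $xHx^{-1}\subset\Gamma$, and write $h^*=xhx^{-1}$. We must show that $x\in\Gamma\cdot\overline{C_\Gamma(H)}$. We may multiply $x$ on the left by elements of $\Gamma$ at any stage.

**Step 1: matching the reduction curves.**

Among the $H$-invariant multicurves with the property in (F8), choose one, $\sigma$, minimal under inclusion. We claim that every $\gamma\in\sigma$ lies in $\sigma(h)$ for some $h\in H_0$.

Suppose this fails for $\gamma$. Since $H_0$ is normal in $H$, it fails for every curve of the orbit $H\gamma$. A curve bounding a pseudo-Anosov component of $h$ belongs to $\sigma(h)$. So $H_0$ is trivial on every component adjacent to $H\gamma$.

Glue these components together along $H\gamma$. Each $h\in H_0$ acts on the result as a multitwist about $H\gamma$. All its exponents vanish, since a curve with nonzero exponent would lie in $\sigma(h)$. Thus $\sigma\setminus H\gamma$ still has the property in (F8). This contradicts minimality and proves the claim.

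By Lemma 5.1, for each $\gamma\in\sigma$ there is a curve $\gamma'$ with $x[\gamma]=[\gamma']$. By (F2a), the corresponding Dehn twists satisfy $x\tau_\gamma x^{-1}=\tau_{\gamma'}$. The twists $\tau_{\gamma'}$ are therefore distinct and commute, so the curves $\gamma'$ form a multicurve.

Applying (F2a) again gives $x\in\Gamma\cdot\overline{\Gamma_\sigma}=\Gamma\cdot\overline{\Gamma^0_\sigma}$. We may thus assume that $x\in\overline{\Gamma^0_\sigma}$. Then $h^*\in\Gamma\cap\overline{\Gamma_\sigma}=\Gamma_\sigma$ for all $h\in H$.

**Step 2: matching the pieces.**

Let $r$ be the cutting homomorphism from $\Gamma_\sigma$ to the mapping class group of the possibly disconnected surface $S\setminus\sigma=\bigsqcup S_i$. Its kernel is the twist group $T$. Complete the target so that $\prod\check\Gamma(S_i)$ is an open subgroup. By (F2b), $r$ extends continuously to $\overline{\Gamma_\sigma}$ with kernel $\overline T$. In particular $\Gamma\cap\overline T=T$.

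Write $r(x)=(x_i)$. Since $x$ preserves each component, $h$ and $h^*$ permute the components in the same way.

Choose one component $S_i$ from each $H$-orbit. Let $H_i\le\Gamma(S_i)$ be the image of its stabilizer in $H$. This group is finitely generated. Either it contains a pseudo-Anosov class, or it is a subquotient of $H/H_0$ and so is finite and solvable. By Propositions 5.4 and 4.2, it is rigid.

We have $x_iH_ix_i^{-1}\subset\Gamma(S_i)$, because these conjugates are restrictions of the classes $h^*$. Choose $g_{i,n}\in\Gamma(S_i)$ converging to $x_i$ and conjugating $H_i$ as $x_i$ does. Define a mapping class $g_n$ of $S\setminus\sigma$ by
$$g_n|_{hS_i}=r(h^*)\,g_{i,n}\,r(h)^{-1}\qquad(h\in H).$$
By the choice of $g_{i,n}$, the right side depends only on the component $hS_i$. By construction $g_n\to r(x)$, and
$$g_n\,r(h)\,g_n^{-1}=r(h^*)\qquad\text{for all }h\in H.$$

For large $n$, the class $g_n$ lies in $\prod P\Gamma(S_i)$, so it lifts to $\Gamma^0_\sigma$. Multiply $x$ on the left by the inverse of one such lift. Then $r(x)\in\overline{r(D)}$, where
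$$D=\{d\in\Gamma^0_\sigma:\ r(d)\text{ centralizes }r(H)\}.$$
Since $T\le D$ and $\ker r=\overline T$, it follows that $x\in\overline D$.

**Step 3: matching the twists.**

Let $h_1,\dots,h_s$ generate $H$. Define
$$z:\overline D\to\overline T^{\,s},\qquad z(d)=\bigl(dh_\nu d^{-1}h_\nu^{-1}\bigr)_{\nu=1}^s.$$
This is a continuous homomorphism, because $\overline D$ centralizes $\overline T$. It maps $D$ onto a subgroup $Q$ of the free abelian group $T^s$. It therefore maps $\overline D$ onto $Q\otimes\hat{\mathbb Z}$.

The coordinates of $z(x)$ lie in $\Gamma\cap\overline T=T$. Hence
$$z(x)\in(Q\otimes\hat{\mathbb Z})\cap T^s=Q.$$
After multiplying $x$ by an element of $D$, we may assume that $z(x)=1$.

Put $D_1=D\cap\ker z$, a subgroup of $C_\Gamma(H)$. The isomorphism $Q\cong D/D_1$ induces a surjection $Q\otimes\hat{\mathbb Z}\to\overline D/\overline{D_1}$. Its composite with $z$ is the inclusion of $Q\otimes\hat{\mathbb Z}$ in $\overline T^{\,s}$. So $z$ is injective on $\overline D/\overline{D_1}$, and
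$$x\in\ker z=\overline{D_1}\subset\overline{C_\Gamma(H)}.$$
This proves that $H$ is rigid.

Finally, if $x$ centralizes $H$, then so do the approximating mapping classes given by rigidity. Thus $C_{\check\Gamma}(H)=\overline{C_\Gamma(H)}$. ∎

## 7. Consequences

*Proof of Corollary B.* Apply Theorem A to $H=\langle f\rangle$. This gives the centralizer formula. It also shows that an element of $\Gamma$ which is conjugate to $f$ in $\check\Gamma$ is conjugate to $f$ in $\Gamma$. By compactness, the closure of the conjugacy class of $f$ is its $\check\Gamma$-conjugacy class. The stated map is a continuous bijection between compact Hausdorff spaces. ∎

*Proof of Corollary C.* (1) Let $\Delta$ be a congruence subgroup, and suppose $f,f'\in\Delta$ are conjugate in every congruence quotient of $\Delta$. By compactness, $xfx^{-1}=f'$ for some $x\in\overline\Delta$. By Theorem A, $x=\lim g_n$ with $g_n\in\Gamma$ and $g_nfg_n^{-1}=f'$. Since $\overline\Delta$ is open, $g_n\in\overline\Delta\cap\Gamma=\Delta$ for large $n$.

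(2) In genus at most $2$, every finite-index subgroup is a congruence subgroup [As, B2].

(3) We may assume $n\geq3$. The quotient of $B_n$ by its centre is a finite-index subgroup of the mapping class group of the sphere with $n+1$ punctures. Let $\Delta\le B_n$ have finite index, and suppose $f,f'\in\Delta$ are conjugate in all finite quotients of $\Delta$. By (2), $f'=gfg^{-1}c$ with $g\in\Delta$ and $c$ central in $B_n$. The exponent sums of $f$ and $f'$ agree, as one sees in finite cyclic quotients. The exponent sum is injective on the centre, so $c=1$. ∎

Theorem A also removes the disjointness hypothesis from Boggi's description of the centralizer of a set of Dehn twists in $\Gamma$.

**Corollary 7.1.** *For arbitrary nonperipheral essential simple closed curves $\gamma_1,\dots,\gamma_s$,*
$$C_{\check\Gamma}(\tau_{\gamma_1},\dots,\tau_{\gamma_s})=\bigcap_i\overline{\Gamma_{\gamma_i}}=\overline{\bigcap_i\Gamma_{\gamma_i}}.$$

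*Proof.* Each group contains the next. The first is contained in the centralizer of $H=\langle\tau_{\gamma_1}^3,\dots,\tau_{\gamma_s}^3\rangle\le\Gamma[3]$. Since $C_\Gamma(H)=\bigcap_i\Gamma_{\gamma_i}$, Theorem A identifies that centralizer with the last group. ∎

Finally, Corollary C(1) cannot be extended to all finite-index subgroups without solving the congruence subgroup problem.

**Proposition 7.2.** *Let $G=\Gamma(S,\{P\})$ for a point $P\in S$. Every finite-index subgroup of $G$ is conjugacy separable if and only if every finite-index subgroup of $G$ is a congruence subgroup.*

*Proof.* One direction is Corollary C(1). Conversely, suppose all finite-index subgroups are conjugacy separable. By Minasyan's criterion [Mi], $C_G(f)$ is then dense in $C_{\hat G}(f)$ for every $f\in G$.

Let $\mathcal N$ be the kernel of $\hat G\to\check\Gamma(S\setminus\{P\})$. By (F3), it meets the normal point-pushing subgroup $\hat\Pi$ trivially, so it centralizes $\hat\Pi$. Choose a pseudo-Anosov $f\in\Pi$ [Kr]. The group $\langle f\rangle$ has finite index in $C_G(f)$. So every element of $\mathcal N$ has the form $gf^k$ with $g\in G$ and $k\in\hat{\mathbb Z}$.

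Projecting to $\check\Gamma(S)$ shows that $g\in\Pi$. Hence $gf^k\in\mathcal N\cap\hat\Pi=1$. ∎
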